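\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\MZ}{\mathbb{Z}}
\newcommand{\MQ}{\mathbb{Q}}
\newcommand{\MP}{\mathbb{P}}
\newcommand{\MA}{\mathbb{A}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Kriz}{K\v r\'\i\v z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

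\title{Finitely many functional equations in motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to torsion of bounded exponent, each higher Chow group of a field of characteristic zero has generators and relations made up of subvarieties of bounded degree. The bounds are independent of the field, and the same holds for smooth projective curves. The proof carries out Quillen's finiteness argument for $K$--groups in constructible families and then separates the weights by Adams operations.

It follows that in every weight there is a complex, given in each degree by finitely many algebraic formulas, which computes the rational motivic cohomology of all these fields. Moreover, all linear relations between the motivic polylogarithms of a given weight follow from finitely many functional equations involving auxiliary symbols.
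\end{abstract}

\maketitle

\section{Introduction}

The motivic cohomology of a field $F$ is the homology $CH^p(F,n)$ of Bloch's cycle complex $Z^p(F,\bullet)$ \cite{Bl86}. This complex involves subvarieties of arbitrarily large degree. To compute with it, one would like to have a finite list of formulas for cycles and a finite list of rules relating them, both valid over all fields. The model is the following theorem:

\begin{thm}[Nesterenko -- Suslin \cite{NS}, Totaro \cite{To}]
The group $CH^p(F,p)$ is generated by the $F$-rational points of the $p$-cube and is isomorphic to Milnor's group $K^M_p(F)$.
\end{thm}

So for $n=p$ one family of generators suffices, with multilinearity and the Steinberg relation as rules. Two lines of work go beyond this case.

The first one deals with explicit cycles. By Suslin's theorem \cite{Su}, the group $CH^2(F,3)\otimes\MQ$ is governed by the five-term equation of the dilogarithm. Gangl and M\"uller-Stach \cite{GMS} realized this equation by boundaries in the rational cycle complex. Petras \cite{Pe} did so integrally and used the result to find generators of $CH^2(F,3)$ for some number fields. Zhao \cite{Zh} treated Goncharov's equation for the trilogarithm, assuming the Beilinson -- Soul\'e conjecture in weight two. Following Gerdes \cite{Ge}, Petras also records the conjecture that fractional linear cycles generate in all codimensions \cite[Sect.~2]{Pe}.

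The second one is Goncharov's program of computing $CH^p(F,n)\otimes\MQ$ by complexes built from functional equations of polylogarithms \cite{Go}. Bolbachan \cite{Bol} has settled the case $n=p+1$. Kupers, Rudenko and Sierra \cite{KRS1,KRS2} have found a Lie coalgebra with finitely many families of generators and relations in each weight, and they conjecture that its cohomology is rational motivic cohomology. They prove this for number fields. For arbitrary fields they prove it in weight three, up to a contribution from $CH^2(F,4)$.

Both approaches presuppose that finitely many families of cycles and of relations are enough. In this article we prove this, in all weights and degrees, for fields of characteristic zero and also for curves over them. No vanishing conjecture is assumed. Let $Z^p_{\le d}(X,\bullet)$ be the subcomplex spanned by the subvarieties of degree at most $d$ (see Section \ref{sec:chow}). The number of components of a cycle is not restricted.

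\begin{thm}\label{thm:main}
For every $n\ge 0$ there is an integer $M\geq 1$, without prime factors greater than $n+2$, with the following property. Fix $p$, $m$ and $e$. Then there is an integer $D$, and for every $d$ an integer $d'$, such that for every field $F$ of characteristic zero, and for $X=\Spec(F)$ or $X\subset\MP^m_F$ any smooth projective geometrically connected curve of degree $e$:
\begin{enumerate}
\item[(i)] every element of $M\cdot CH^p(X,n)$ is represented by a cycle in $Z^p_{\le D}(X,n)$;
\item[(ii)] if $z\in Z^p_{\le d}(X,n)$ is a boundary, then $Mz\in\partial Z^p_{\le d'}(X,n+1)$.
\end{enumerate}
\end{thm}

The same method produces small motivic complexes in every weight.

\begin{thm}\label{thm:complex}
For every $p$ there are smooth $\MQ$-varieties $S_0,S_1,\ldots$ and, on each connected component of $S_n$, a finite $\MZ$-linear combination of morphisms to $S_{n-1}$ and an algebraic family of cycles in $Z^p(-,n)$, with the following property. For every field $F$ of characteristic zero these data define a complex and a map of complexes
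$$\MZ[S_\bullet(F)]\longrightarrow Z^p(F,\bullet).$$
The kernel and the cokernel of the induced map on $H_n$ are killed by a positive integer depending only on $p$ and $n$.
\end{thm}

Finally, Bloch and \Kriz\ \cite{BK} construct from the cycle complexes a Lie coalgebra $\mathcal{M}_F$ containing elements $Li_p(a)$ for $a\in U(F)$, where $U=\MP^1\setminus\{0,1,\infty\}$. For these we obtain a substitute for the five-term equation.

\begin{thm}\label{thm:polylog}
For every $p\geq 1$ there are a $\MQ$-variety $G$ containing $U$ as a connected component, finitely many $\MQ$-varieties $R_\nu$, and finite formal sums $\sum_j c_{\nu j}[g_{\nu j}]$ of morphisms $g_{\nu j}:R_\nu\to G$ with rational coefficients, with the following property. Let $F$ be any field of characteristic zero, $a_i\in U(F)$ and $n_i\in\MQ$. Then $\sum_i n_iLi_p(a_i)=0$ in $\mathcal{M}_F$ if and only if $\sum_i n_i[a_i]\in\MQ[G(F)]$ is a linear combination of the elements
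$$\sum_j c_{\nu j}[g_{\nu j}(x)],\qquad x\in R_\nu(F).$$
\end{thm}

These are existence theorems, and they do not settle the conjectures above. We do not make the bounds $D$, $d'$ or the formulas explicit, and we do not show that the cycles can be chosen fractional linear. We do not know whether one can take $M=1$ in Theorem \ref{thm:main}, or $G=U$ in Theorem \ref{thm:polylog}. Some restriction on $X$ is necessary, since Theorem \ref{thm:main} fails for threefolds (Remark \ref{rem:clemens}).

We never reduce the degree of an individual cycle. Instead, we regard the cycle complexes of all fields as one sheaf for the constructible topology. Boundedness of generators and relations then becomes a compactness property of this sheaf, as in Brown's criterion for modules of type $FP_\infty$ \cite{Br} and Lurie's almost compact objects \cite[7.2.4]{Lu}. We prove this property for $K$--theory by adapting Quillen's proof of finite generation for curves over finite fields \cite{Qu,Gr}, with bounded families of vector bundles in place of finite sets. Adams operations, used as in \cite{So} to separate weights up to bounded torsion, transfer it to the cycle complex.

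\medskip
\paragraph*{\textit{Notation}}
All fields have characteristic zero, and $k$ is a base field; for the three theorems above $k=\MQ$. A variety is a reduced separated scheme of finite type, possibly reducible. Subvarieties occurring in cycles are integral. Complexes are graded homologically and are regarded as Eilenberg -- MacLane spectra when convenient. A spectrum is $c$-connective if $\pi_i=0$ for $i<c$. Colimits of spaces and spectra are homotopy colimits.

\section{Bloch's higher Chow groups}\label{sec:chow}

We work with the cubical version. Let $\Box^n=(\MP^1\setminus\{1\})^n$, with coordinates $z_1,\ldots,z_n$. Its faces are obtained by setting some coordinates equal to $0$ or $\infty$. Let $X\subset\MP^m_F$ be smooth and projective of dimension $\delta$. A closed subvariety of $X\times\Box^n$ is \emph{admissible} if it meets all faces properly. It is \emph{degenerate} if it is pulled back along a coordinate projection $\Box^n\to\Box^{n-1}$.

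Let $Z^p(X,n)$ be the free abelian group on the admissible subvarieties of codimension $p$, modulo the degenerate ones. The nondegenerate ones form a basis. The boundary is $\partial=\sum_i(-1)^{i-1}(\partial_i^0-\partial_i^\infty)$, and $CH^p(X,n)$ is the homology in degree $n$. Note that $Z^p(X,n)=0$ for $p>n+\delta$.

\begin{defn}
The \emph{degree} of a subvariety of $X\times\Box^n$ is the degree over $F$ of its closure in $\MP^m\times(\MP^1)^n$ under the Segre embedding. We write $Z^p_{\le d}(X,n)$ for the subgroup spanned by the basis elements of degree at most $d$.
\end{defn}

\begin{lem}
The groups $Z^p_{\le d}(X,n)$ form a subcomplex, which is preserved by extension of the field $F$.
\end{lem}

\begin{proof}
Let $Z$ be admissible of dimension $q\geq 1$, with closure $\overline Z$. Let $H$ be the hyperplane class of the Segre embedding and $h_i$ the class of $\{z_i=0\}$. A component of $\partial_i^0Z$ or $\partial_i^\infty Z$ has degree at most $\overline Z\cdot h_i\cdot H^{q-1}$. This is at most $\overline Z\cdot H^q$ because $H-h_i$ is nef. After a field extension, the degrees of the components of a subvariety add up to its degree.
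\end{proof}

\section{The motivic filtration}

Our tool for studying the cycle complex is its relation to the $K$--theory spectrum. We need this relation in a functorial form. A presheaf on smooth $k$-varieties is extended to smooth varieties over fields $F\supset k$ by taking the colimit over their smooth models.

\begin{thm}[\cite{FS,Le08}; for (iii) see \cite{Ri}, {\cite[Sect.~3.3]{BH}, \cite[App.~B]{EM}}]\label{thm:filtration}
There is a tower $\cdots\to K^{(1)}\to K^{(0)}=K$ of presheaves of spectra on smooth $k$-varieties with the following properties.
\begin{enumerate}
\item[(i)] The cone $K^{(j)}/K^{(j+1)}$ is the presheaf $R\Gamma_{Zar}(-,\MZ(j))[2j]$ of motivic cohomology.
\item[(ii)] If $X$ is smooth of dimension $\delta$ over a field $F\supset k$, then $K^{(j)}(X)$ is $(j-\delta)$-connective.
\item[(iii)] For every integer $a\geq2$, the tower $K^{(\bullet)}[1/a]$ has an endomorphism $\psi^a$ which induces multiplication by $a^j$ on its $j$-th graded piece.
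\end{enumerate}
\end{thm}

Property (ii) can be read off from the homotopy coniveau model of \cite{Le08}: the variety $X\times\Delta^q$ has no nonempty closed subset of codimension at least $j$ if $q<j-\delta$.

We shall also use the shape of the comparison between motivic cohomology and higher Chow groups. Let $z^p(X,\bullet)$ be Bloch's simplicial complex, and let $z_{equi}(\MA^p,0)$ be the presheaf of relative zero-cycles on $\MA^p$.

\begin{prop}\label{prop:comparison}
For $X$ smooth and projective over $F$, the natural maps
$$R\Gamma_{Zar}(X,\MZ(p))[2p]\longleftarrow z_{equi}(\MA^p,0)(X\times\Delta^\bullet)\longrightarrow z^p(X\times\MA^p,\bullet)\longleftarrow z^p(X,\bullet)$$
are quasiisomorphisms. The complexes $z^p(X,\bullet)$ and $Z^p(X,\bullet)$ are quasiisomorphic through a double complex of cycles on the products $X\times\Delta^a\times\Box^b$.
\end{prop}

For the first map see \cite[Thm.~16.7]{MVW} and \cite[Thm.~8.1]{FV}. The second is an inclusion; see \cite[Lecture~19]{MVW}. The third is flat pull-back \cite{Bl86}. The last assertion is proved in \cite[Sect.~4]{Le94}.

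\section{The setup}\label{sec:setup}

Throughout this section $B$ is a smooth $k$-variety and $\cX\subset\MP^m_B$ is smooth and projective over $B$, of relative dimension $\delta$. From now on varieties are understood to be equipped with a morphism to $B$, and products are taken over $B$. Likewise a field $F$ comes with a point of $B(F)$. We write $\cX_S$ and $\cX_F$ for the base changes.

A \emph{stratification} of a variety is a finite partition into smooth connected affine locally closed subvarieties. A \emph{constructible map} $S\to S'$ is given by morphisms on the strata of some stratification of $S$. Two such maps are identified if they agree on points with values in fields. Varieties and constructible maps form a category with finite limits.

\begin{defn}
A \emph{sheaf} of abelian groups or of spectra is a contravariant functor $E$ on this category which takes finite disjoint unions to products. Its \emph{value at a field} is the filtered colimit
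$$E(F)=\colim_{\Spec(F)\to S}E(S).$$
\end{defn}

Limits, colimits, homotopy groups and truncations of sheaves of spectra are computed separately for each $S$. Evaluation at $F$ commutes with colimits, homotopy groups and truncations.

\begin{lem}\label{lem:points}
A sheaf of abelian groups whose values at all fields vanish is zero. Hence equivalences and connectivity of sheaves of spectra can be checked on fields.
\end{lem}

\begin{proof}
Let $x\in E(S)$ and let $s$ be a generic point of $S$. There is a factorization $\Spec(k(s))\to S'\to S$ such that $x$ vanishes on $S'$. The first map spreads out to a section over an open neighborhood of $s$, so $x$ vanishes there. Now use noetherian induction.
\end{proof}

A presheaf $E$ on smooth connected affine varieties has an \emph{associated sheaf}
$$S\longmapsto\colim_{\{S_i\}}\ \prod_iE(S_i),$$
the colimit running over the stratifications of $S$. Formally, one extends $E$ to disjoint unions by products and takes the left Kan extension. The value of this sheaf at $F$ is the usual colimit of $E$ over smooth models of $F$. We define the smash product of sheaves as the sheaf associated with the objectwise one.

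For a presheaf of spaces $Y$, let $\MS[Y]$ be the sheaf associated with $\Sigma^\infty_+Y$. Its value at $F$ is $\Sigma^\infty_+Y(F)$. For a variety $S$ we have $\map(\MS[S],T)=T(S)$, where $\map$ denotes the mapping spectrum. Similarly, the free sheaf of abelian groups $\MZ[S]$ has the values $\MZ[S(F)]$. A section of $\MZ[S']$ over $S$ is given, on each stratum of some stratification, by a finite linear combination of morphisms to $S'$.

\begin{defn}
A \emph{test system of level $n$} is a filtered diagram $T=(T_\alpha)$ of sheaves of spectra with $\pi_iT_\alpha=0$ for all $i>n$ and all $\alpha$. We put
$$\Phi_T(E)=\cone\Big(\colim_\alpha\map(E,T_\alpha)\longrightarrow\map\big(E,\colim_\alpha T_\alpha\big)\Big).$$
A sheaf of spectra $E$ is \emph{of finite type} if it is $c$-connective for some $c$ and $\Phi_T(E)=0$ for all test systems $T$ of all levels.
\end{defn}

The functor $\Phi_T(E)$ is exact in $E$ and in $T$. If $T$ has level $n$ and $E$ is $c$-connective, both spectra in the definition have no homotopy above degree $n-c$. Therefore
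\begin{equation}\label{eq:range}
\pi_i\Phi_T(E)=0\qquad\text{for } i\ge n-c+2 .
\end{equation}

\begin{lem}\label{lem:rules}
\begin{enumerate}
\item[(i)] For every variety $S$ the sheaf $\MS[S]$ is of finite type. Shifts, cones and retracts of sheaves of finite type are of finite type.
\item[(ii)] Suppose that for every $c$ there is a map $E'\to E$ with $c$-connective cone and with $E'$ of finite type. Then $E$ is of finite type.
\item[(iii)] The realization of a simplicial object whose terms are $0$-connective and of finite type is of finite type. So is a bounded below complex of sheaves of abelian groups whose terms are of finite type.
\item[(iv)] For every variety $S$ the sheaf $\MZ[S]$ is of finite type.
\item[(v)] If $E$ and $E'$ are of finite type, so is $E\wedge E'$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $\map(\MS[S],T)=T(S)$ and exactness, and (ii) follows from \eqref{eq:range}. For (iii), apply (i) and (ii) to the skeleta of the fat realization, respectively to the brutal truncations. For (iv), write $\MZ[S]=H\MZ\wedge\MS[S]$ and use a cell structure on $H\MZ$ with finitely many cells in each dimension.

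For (v) we have $\map(E\wedge E',T_\alpha)=\map(E,T'_\alpha)$, where
$$T'_\alpha(S)=\map\big(E',T_\alpha(S\times-)\big).$$
The $T'_\alpha$ form a test system because $E'$ is bounded below. Their formation commutes with the colimit over $\alpha$ because $E'$ is of finite type. Thus $\Phi_T(E\wedge E')=\Phi_{T'}(E)=0$.
\end{proof}

The next two lemmas will be applied to $K$--theory. We write $|\mathcal C|$ for the classifying space of a category $\mathcal C$.

\begin{lem}\label{lem:category}
Let $\mathcal C$ be a presheaf of categories. Suppose that there is a family $u$ of objects over a variety $S$ such that, for every field $F$, every object of $\mathcal C(F)$ is isomorphic to $u_x$ for some $x\in S(F)$. Suppose also that the morphisms $u_x\to u_y$ are represented by a scheme of finite type over $S\times S$. Then $\MS[|\mathcal C|]$ is of finite type.
\end{lem}

\begin{proof}
These data define a category in schemes of finite type with object scheme $S$. It maps to $\mathcal C$, and this map is an equivalence of categories on every field. Apply Lemma \ref{lem:rules}(iii) to its nerve.
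\end{proof}

\begin{lem}\label{lem:deloop}
Let $E$ be a $1$-connective sheaf of spectra. If $\MS[\Omega^\infty E]$ is of finite type, then so is $E$.
\end{lem}

\begin{proof}
Put $E_j=\Omega^\infty\Sigma^jE$. Then $E_{j+1}$ is the bar construction on $E_j$, the realization of a simplicial object with terms $E_j^{\times q}$. By induction and Lemma \ref{lem:rules}(iii),(v), all $\MS[E_j]$ are of finite type. So are their summands $\Sigma^\infty E_j$. By Freudenthal's theorem the cone of $\Sigma^{-j}\Sigma^\infty E_j\to E$ is $j$-connective. Now apply Lemma \ref{lem:rules}(ii).
\end{proof}

We turn to cycles. Fix $p$. Let $\cZ_n(S)$ be the group of families $(z_s)_{s\in S}$, with $z_s\in Z^p(\cX_{k(s)},n)$, which are \emph{constructible} in the following sense: on each stratum of some stratification, the family is a linear combination of the fiber cycles of closed subschemes which are flat over that stratum. By generic flatness, the boundary preserves constructibility. So we get a complex of sheaves $\cZ$. Requiring $z_s\in Z^p_{\le d}$ for all $s$ defines a subcomplex $\cZ_{\le d}$.

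Every subvariety over $F$ spreads out to a flat family over some integral base. After shrinking the base, all fibers have the same degree, and they are admissible if the given subvariety is. Moreover, field extension is injective on cycles. Hence
$$\cZ(F)=Z^p(\cX_F,\bullet),\qquad\cZ_{\le d}(F)=Z^p_{\le d}(\cX_F,\bullet),\qquad\cZ=\colim_d\cZ_{\le d}.$$
Let $\cK^{(j)}$ be the sheaf associated with $S\mapsto K^{(j)}(\cX_S)$, and put $\cK=\cK^{(0)}$. By Theorem \ref{thm:filtration}(ii), $\cK^{(j)}$ is $(j-\delta)$-connective.

\begin{prop}\label{prop:graded}
There is an equivalence $\cZ\simeq\cK^{(p)}/\cK^{(p+1)}$.
\end{prop}

\begin{proof}
The first two terms in Proposition \ref{prop:comparison}, evaluated on $\cX_S$, are presheaves in $S$, and we take the associated sheaves. For the other complexes in that proposition we take sheaves of constructible families, as above. A relative cycle over $\cX_S\times\Delta^q$ gives a constructible family by pull-back to the points of $S$. The remaining maps are built from inclusions, flat pull-backs and intersections with faces, so they preserve constructibility. We obtain a chain of maps of sheaves. They are equivalences by Proposition \ref{prop:comparison} and Lemma \ref{lem:points}. Conclude by Theorem \ref{thm:filtration}(i).
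\end{proof}

\begin{prop}\label{prop:bounded}
For every $d$ the complex $\cZ_{\le d}$ is of finite type.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rules} it suffices to treat the sheaves $A=(\cZ_{\le d}/\cZ_{\le d-1})_n$ for $d\geq1$. Consider the Chow variety of effective cycles of codimension $p$ and degree $d$ on the fibers of $\cX\times(\MP^1)^n\to B$. In characteristic zero its $F$-points are the effective cycles defined over $F$ \cite[I.3]{Ko}. Take the constructible subset where all geometric components are closures of nondegenerate admissible subvarieties. Let $C_d$ be the disjoint union of the strata of a stratification of this subset. Addition of cycles is a constructible map
$$C':=\coprod_{0<a<d}C_a\times C_{d-a}\longrightarrow C_d .$$
An element of $C_d(F)$ lies outside the image of $C'(F)$ exactly when it is an integral subvariety with multiplicity one. These elements form a basis of $A(F)$. Hence the complex
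$$\cdots\to\MZ[C'\times_{C_d}C']\to\MZ[C']\to\MZ[C_d]\to A\to0$$
obtained from the \v Cech nerve is exact on every field. By Lemma \ref{lem:rules}(iii),(iv), the sheaf $A$ is of finite type.
\end{proof}

\section{Relations}\label{sec:relations}

In this section we assume that we are in one of two cases:
\begin{itemize}
\item $\delta=0$ and $\cX=B$;
\item $\delta=1$, the fibers are geometrically connected of degree $e$, and there is a hyperplane section $\infty\subset\cX$ which is finite \'etale over $B$.
\end{itemize}
All the curves in Theorem \ref{thm:main}, for fixed $m$ and $e$, are fibers of one such family over $k=\MQ$. Indeed, their genus is bounded, so they are parametrized by a subscheme of finite type of the Hilbert scheme. By Bertini's theorem and noetherian induction, it has a stratification with a transversal hyperplane on each stratum. Let $B$ be the disjoint union of the strata.

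The main step is the following integral statement.

\begin{prop}\label{prop:K}
The sheaf $\cK$ is of finite type.
\end{prop}

For $\delta=1$ there is a localization sequence $K(\infty_S)\to K(\cX_S)\to K((\cX\setminus\infty)_S)$, natural in $S$. So it suffices to treat the sheaf associated with $S\mapsto K(\cY_S)$, where $\cY$ is either finite \'etale over $B$ or equal to $\cX\setminus\infty$. Let $Q(S)$ be Quillen's $Q$-construction on the vector bundles over $\cY_S$. Since $|Q|=\Omega^\infty\Sigma K$, Lemma \ref{lem:deloop} reduces us to showing that $\MS[|Q|]$ is of finite type. Let $Q_r\subset Q$ be the full subcategory of bundles whose rank is everywhere at most $r$.

We begin with $\cY=\cX\setminus\infty$ and recall Quillen's description of this filtration (\cite{Qu}; see also \cite{Ka}). Fix $r\geq1$, and let $\cG(S)$ be the groupoid of bundles $P$ of rank $r$ on $\cY_S$. Let $\cT(P)$ be the poset of subbundles $0\ne V\ne P$. Let $J(P)$ be the poset of layers $P_0\subset P_1$ of subbundles, other than $0\subset P$. The morphisms $P_1/P_0\to P$ in $Q_r$ give a square
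$$\begin{array}{ccc}|J|_{h\cG}&\longrightarrow&|Q_{r-1}|\\ \downarrow&&\downarrow\\ |\cG|&\longrightarrow&|Q_r|\end{array}$$
together with a homotopy, all natural in $S$. Here the subscript $h\cG$ denotes the colimit over $P\in\cG$. The square is a homotopy push-out, because $J(P)$ is equivalent to the category of objects of $Q_{r-1}$ over $P$, and every morphism of $Q_r$ with source of rank $r$ is an isomorphism. Furthermore, $|J(P)|$ is the edgewise subdivision of the unreduced suspension of $|\cT(P)|$. Thus
\begin{equation}\label{eq:rank}
\begin{gathered}
\MS[|Q_r|]/\MS[|Q_{r-1}|]\simeq\Sigma\,St_r,\\
St_r:=\cone\big(\MS[|\cT|_{h\cG}]\to\MS[|\cG|]\big).
\end{gathered}
\end{equation}
Over a field $F$, the scheme $\cY_F$ is the spectrum of a Dedekind domain, and $\cT(P)$ is the Tits building of the generic fiber of $P$. By the Solomon -- Tits theorem, $\Sigma\,St_r$ is $r$-connective.

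It remains to see that $St_r$ is of finite type. The bundles $P$ have infinite-dimensional automorphism groups, so Lemma \ref{lem:category} does not apply directly. As in \cite{Gr}, we extend them to $\cX$.

Let us first work over a field. A \emph{lattice} of $P$ is a vector bundle $L$ on $\cX_F$ extending $P$. We view it as a subsheaf of the direct image of $P$. Let $\cL(P)$ be the simplicial set whose $q$-simplices are the chains of lattices
\begin{equation}\label{eq:chain}
L_0\subset L_1\subset\ldots\subset L_q\subset L_0(\infty).
\end{equation}
For $V\in\cT(P)$, a lattice $L$ induces lattices $L\cap V$ of $V$ and $L/V$ of $P/V$. We call $L$ \emph{$V$-unstable} if
$$\mu_{\min}(L\cap V)>\mu_{\max}(L/V),$$
where $\mu_{\min}$ and $\mu_{\max}$ are the smallest and the largest Harder -- Narasimhan slope. Equivalently, $L\cap V$ is a step of the Harder -- Narasimhan filtration of $L$. Both slopes are monotone under inclusions of bundles of the same rank. Both increase by $e$ under the twist by $\infty$. Let $\cL_V\subset\cL(P)$ consist of the simplices all of whose vertices are $V$-unstable, and put $\cL'(P)=\bigcup_V\cL_V$.

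\begin{lem}\label{lem:contract}
For every chain $V_1\subsetneq\ldots\subsetneq V_s$ in $\cT(P)$, the simplicial set $\cL_{V_1}\cap\ldots\cap\cL_{V_s}$ is contractible. This includes the case $s=0$, that is, $\cL(P)$ itself.
\end{lem}

\begin{proof}
Let $N$ be a lattice of a subbundle of $P$. Then $L\mapsto L+N$ is a simplicial self-map of $\cL(P)$. It is homotopic to $L\mapsto L+N(\infty)$ by the usual prism, because $L_q+N(\infty)\subset(L_0+N)(\infty)$ for every chain \eqref{eq:chain}.

Let $Y$ be a finite simplicial subset of the intersection, and put $V_{s+1}=P$. Choose a lattice $N_{s+1}$ of $P$ containing all vertices of $Y$. For $h=s,s-1,\ldots,1$ choose a lattice $N_h$ of $V_h$ so large that
\begin{equation}\label{eq:large}
\mu_{\min}(N_h)>\mu_{\max}\big((N_{h+1}+\ldots+N_{s+1})/V_h\big).
\end{equation}
For $1\le i\le s+1$ and $t\geq0$ define on $Y$ the map
$$f_{i,t}(L)=L+N_1+\ldots+N_{i-1}+N_i(-t\infty).$$
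We claim that $f_{i,t}(L)$ is $V_h$-unstable for all $h\le s$. If $h\geq i$, passing from $L$ to $f_{i,t}(L)$ can only enlarge the intersection with $V_h$, and it does not change the quotient. If $h<i$, the intersection with $V_h$ contains $N_h$, and the quotient is contained in $(N_{h+1}+\ldots+N_{s+1})/V_h$. In this case the claim follows from \eqref{eq:large}. The same argument shows that $N_1+\ldots+N_{s+1}$ lies in the intersection, which is therefore nonempty.

So $f_{i,t+1}$ and $f_{i,t}$ are homotopic inside the intersection. For large $t$, the map $f_{1,t}$ is the inclusion of $Y$, and $f_{i,t}=f_{i-1,0}$ for $i>1$. Finally $f_{s+1,0}$ is constant. Hence the inclusion of $Y$ is null-homotopic.
\end{proof}

\begin{lem}\label{lem:steinberg}
The sheaf $St_r$ is of finite type.
\end{lem}

\begin{proof}
Lattices, and hence $\cL(P)$, make sense over any base $S$. There we call a lattice $V$-unstable if it is so at every point of $S$. The Harder -- Narasimhan filtration commutes with field extensions, and the filtration of a generic fiber spreads out to that of all fibers over a dense open set \cite[Sects.~1.3, 2.3]{HL}. So $\cL$, $\cL_V$ and $\cL'$ become presheaves whose values at fields are the ones defined above. For the same reason, in any family of chains \eqref{eq:chain}, the points where the chain lies in $\cL'$ form a constructible set.

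Let $\mathcal D(P)$ be the bisimplicial set of pairs consisting of a chain $V_0\subset\ldots\subset V_s$ in $\cT(P)$ and a simplex of $\bigcap_i\cL_{V_i}$. There are natural projections
$$|\cT(P)|\longleftarrow|\mathcal D(P)|\longrightarrow|\cL'(P)|.$$
Over a field both are equivalences. For the first one this is Lemma \ref{lem:contract}. For the second one, the subbundles $V$ for which a given simplex of $\cL'(P)$ lies in $\cL_V$ form a nonempty totally ordered set, since they all come from the Harder -- Narasimhan filtration of $L_0$.

The group $\MZ$ acts by $L\mapsto L(\infty)$ on $\cL$, $\cL'$ and $\mathcal D$, and trivially on $\cT$. The projections are equivariant. As $\cL(P)$ is contractible over a field, we obtain
$$\cone\big(\MS[|\cL'|_{h(\cG\times\MZ)}]\to\MS[|\cL|_{h(\cG\times\MZ)}]\big)\simeq St_r\wedge S^1_+ .$$
The right-hand side has $St_r$ as a retract. The left-hand side is the realization of a simplicial object with $q$-th term equivalent to $\MS[|\mathcal H_q|]$. Here $\mathcal H_q$ is the groupoid of chains \eqref{eq:chain} of rank $r$ which, at every point of the base, do not lie in $\cL'$ and satisfy $0\le\deg L_0<re$. By Lemma \ref{lem:rules}(iii) it suffices to check that Lemma \ref{lem:category} applies to $\mathcal H_q$.

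Consider an object of $\mathcal H_q(F)$. Suppose that two consecutive Harder -- Narasimhan slopes of $L_0$ differed by more than $e$, and let $V$ be the corresponding step. Then every lattice between $L_0$ and $L_0(\infty)$ would be $V$-unstable, and the chain would lie in $\cL'$. So consecutive slopes of $L_0$ differ by at most $e$. Consequently all slopes of all $L_i$ lie in the interval $[-re,(r+1)e]$.

By Riemann -- Roch there is an integer $t$, independent of $F$ and of the chain, such that the $L_i(t\infty)$ are generated by a bounded number of global sections. Each $L_i$ therefore comes from an $F$-point of a fixed finite union of Quot schemes. The sequences of maps $L_0\to\ldots\to L_q\to L_0(\infty)$ with the canonical composite form a scheme of finite type over a product of these. In it, the conditions defining $\mathcal H_q$ cut out a constructible set. A stratification of this set carries the required family. Isomorphisms between two chains are represented by a scheme of finite type because $\cX$ is projective over $B$.
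\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
For $\cY=\cX\setminus\infty$, all $\MS[|Q_r|]$ are of finite type by \eqref{eq:rank} and Lemma \ref{lem:steinberg}. The cone of $\MS[|Q_r|]\to\MS[|Q|]$ is $(r+1)$-connective. So $\MS[|Q|]$ is of finite type by Lemma \ref{lem:rules}(ii).

Now let $\cY$ be finite \'etale over $B$. Then Lemma \ref{lem:category} applies to $Q_r$ itself. Indeed, over a field its objects are quotients of $\mathcal O_{\cY}^{\,r}$, and a morphism consists of a layer together with an isomorphism. The scheme $\cY_F$ is the spectrum of a finite product of fields, and $Q_r(F)\to Q(F)$ is the product of the corresponding functors for these fields. Quillen's description \eqref{eq:rank} holds for each factor. Hence the cone of $\MS[|Q_r|]\to\MS[|Q|]$ is again $(r+1)$-connective, and we conclude as before.
\end{proof}

Next we pass from $K$--theory to a single weight.

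\begin{prop}\label{prop:weight}
Let $w=n+\delta$ and $0\le p\le w$. There is an integer $M\geq1$, depending only on $p$ and $w$ and without prime factors greater than $w+1$, which kills $\pi_i\Phi_T(\cZ)$ for all $i\geq0$ and all test systems $T$ of level $n$.
\end{prop}

\begin{proof}
Abbreviate $\Phi[j,j']=\Phi_T(\cK^{(j)}/\cK^{(j'+1)})$, so that $\Phi[p,p]=\Phi_T(\cZ)$ by Proposition \ref{prop:graded}. We have $\Phi_T(\cK)=0$ by Proposition \ref{prop:K}, and $\cK^{(w+1)}$ is $(n+1)$-connective. So \eqref{eq:range} gives
$$\pi_i\Phi[0,w]\cong\pi_{i+1}\Phi_T(\cK^{(w+1)})=0\qquad\text{for }i\geq0 .$$
For such $i$ we therefore have exact sequences
\begin{gather*}
0\longrightarrow\pi_i\Phi[p,w]\longrightarrow\pi_{i-1}\Phi[0,p-1],\\
\pi_{i+1}\Phi[p+1,w]\longrightarrow\pi_i\Phi[p,p]\longrightarrow\pi_i\Phi[p,w].
\end{gather*}

Assume first that an integer $a\geq2$ acts invertibly on all $T_\alpha$. Then $\Phi_T(E)=\Phi_T(E[1/a])$, so $\psi^a$ acts on these sequences. By Theorem \ref{thm:filtration}(iii) and induction on $j'-j$, the operator $\prod_{j\le h\le j'}(\psi^a-a^h)$ kills all homotopy groups of $\Phi[j,j']$. Hence $\pi_i\Phi[p,p]$ is killed by the product of the $\psi^a-a^h$ over $0\le h\le w$, $h\neq p$. On this group $\psi^a$ is multiplication by $a^p$. So it is killed by the nonzero integer
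$$c_a=\prod_{0\le h\le w,\ h\ne p}(a^p-a^h).$$

For general $T$, take coprime integers $a,b\geq2$. The fiber sequence
$$T\longrightarrow T[1/a]\oplus T[1/b]\longrightarrow T[1/ab]$$
shows that $c_a^2c_b$ kills $\pi_i\Phi_T(\cZ)$ for $i\geq0$. Let $M$ be the greatest common divisor of all these integers. If $\ell>w+1$ is a prime, let $a\geq 2$ be a primitive root modulo $\ell$ and put $b=a+\ell$. Then $\ell$ does not divide $c_a^2c_b$, so it does not divide $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the family $\cX=B=\Spec(\MQ)$, respectively the family of curves described at the beginning of this section. We may assume $p\le n+\delta$. Let $M$ be the least common multiple of the integers from Proposition \ref{prop:weight} for $\delta\in\{0,1\}$ and all these $p$.

The truncations $T_d=\tau_{\le n}\cZ_{\le d}$ form a test system of level $n$ with colimit $\tau_{\le n}\cZ$. Since $M$ kills $\pi_0\Phi_T(\cZ)$, there are an integer $D$ and a map
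$$s:\cZ\longrightarrow T_D$$
whose composite with $T_D\to\tau_{\le n}\cZ$ is $M$ times the canonical map. Evaluate at a field $F$ and take $\pi_n$. We see that multiplication by $M$ on $CH^p(\cX_F,n)$ factors through the natural map from $H_n(Z^p_{\le D}(\cX_F,\bullet))$. This proves (i).

For (ii) we may assume $d\geq D$. There are two maps $\cZ_{\le d}\to T_d$, namely the one induced by $s$ and $M$ times the canonical one. They become homotopic in $\tau_{\le n}\cZ$. By Proposition \ref{prop:bounded} we have $\Phi_T(\cZ_{\le d})=0$, so they are already homotopic in $T_{d'}$ for some $d'\geq d$. Let $z\in Z^p_{\le d}(\cX_F,n)$ be a boundary in the full complex. The first map kills its class, because it factors through $\cZ$. Hence $Mz$ vanishes in $H_n(Z^p_{\le d'}(\cX_F,\bullet))$.
\end{proof}

\section{Application to motivic complexes and polylogarithms}

We keep the assumptions of Section \ref{sec:relations}. Call a bounded below complex of sheaves $E$ \emph{rationally of finite type} if $\Phi_T(E)=0$ for every test system $T$ whose homotopy groups are $\MQ$-vector spaces. The complex $\cZ$ has this property. Indeed, any given homotopy group of $\Phi_T(\cZ)$ can be moved to degree $0$ by shifting $T$, and Proposition \ref{prop:weight} applies for every sufficiently large level. The proof of Lemma \ref{lem:rules} shows that the property is preserved by shifts, cones, retracts and derived tensor products.

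\subsection{Small motivic complexes}

\begin{lem}\label{lem:cells}
Let $E$ be rationally of finite type. Then there are a bounded below complex $P$ with terms $P_n=\MZ[S_n]$, for smooth varieties $S_n$, and a map of complexes $P\to E$ which is a quasiisomorphism after tensoring with $\MQ$. On each connected component of $S_n$ the differential is a finite linear combination of morphisms to $S_{n-1}$.
\end{lem}

\begin{proof}
We construct $P$ by induction on the degree, starting from zero in low degrees. Suppose that the terms of degree less than $n$ have been constructed, and that the cone $C$ of the resulting map to $E$ has torsion homology in degrees less than $n$. The complex $C$ is rationally of finite type. Put $H=H_n(C)\otimes\MQ$.

Let $A$ run through the subsheaves of $\MQ$-vector spaces of $H$ which are generated by one section. Taking disjoint unions of varieties shows that they form a directed set, and their union is $H$. So the $(H/A)[n]$ form a test system with colimit zero. Therefore
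$$0=\colim_A\pi_0\map\big(C,(H/A)[n]\big)=\colim_A\Hom(H,H/A).$$
In particular the projection $H\to H/A$ vanishes for some $A$. Thus $H$ is generated by one section over a variety $S_n$.

Taking sections over $S_n$ is exact. So a nonzero multiple of this section lifts to a cycle in $C_n(S_n)=E_n(S_n)\oplus P_{n-1}(S_n)$. Up to sign, its two components define the map $\MZ[S_n]\to E_n$ and the differential $\MZ[S_n]\to P_{n-1}$. The new cone has torsion homology in degrees at most $n$. Finally, replace $S_n$ by the disjoint union of the strata of a sufficiently fine stratification.
\end{proof}

The next proposition says that a rational comparison which holds for all fields is automatically an integral one, up to torsion of bounded exponent.

\begin{prop}\label{prop:integral}
Let $P$ be a complex of sheaves of finite type, and let $C$ be the cone of a map $P\to\cZ$. Suppose that $H_i(C(F))$ is a torsion group for all fields $F$ and all $i\le n$. Then one positive integer kills all these groups.
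\end{prop}

\begin{proof}
Let $T$ be the test system $\tau_{\le n}C\xrightarrow{2}\tau_{\le n}C\xrightarrow{3}\tau_{\le n}C\xrightarrow{4}\cdots$. Its colimit is zero by Lemma \ref{lem:points}. Since $\Phi_T(P)=0$, we get
$$\pi_0\map(C,\tau_{\le n}C)\otimes\MQ\cong\pi_1\Phi_T(C)\cong\pi_1\Phi_T(\cZ).$$
By Proposition \ref{prop:weight}, applied with a sufficiently large level, the group on the right has finite exponent. Being a $\MQ$-vector space, it is zero. So the canonical map $C\to\tau_{\le n}C$ has finite order, and its order kills the groups in question.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Take $\cX=B=\Spec(\MQ)$ and apply Lemma \ref{lem:cells} to $\cZ$. The resulting complex $P$ is of finite type by Lemma \ref{lem:rules}. Now apply Proposition \ref{prop:integral} in degrees at most $n+1$.
\end{proof}

\begin{rem}
The same proof applies to a family of curves, with varieties $S_n$ over $B$.
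\end{rem}

\begin{rem}
The families in Theorem \ref{thm:complex} cannot all consist of closed cycles, even for $CH^2(F,3)$. After stratifying, a constructible family of closed cycles comes from classes in $H^1(S,\MZ(2))$ with $S$ smooth. The regulator of such a class is locally constant on $S(\mathbb C)$. By Borel's theorem \cite{Bo}, the family therefore takes only finitely many values in $CH^2(\overline\MQ,3)\otimes\MQ$, whereas this space has infinite dimension. As with Totaro's cycles, the homology classes arise as linear combinations in which the boundaries cancel.
\end{rem}

\subsection{Polylogarithms}

Let $\cX=B=\Spec(\MQ)$. We recall the construction of \cite{BK}. Let $\mathcal N(j)$ be the complex of alternating admissible cycles of codimension $j$ with rational coefficients, the cycles on $\Box^n$ being placed in homological degree $n-2j$. Up to this shift, alternation is a quasiisomorphism $Z^j(F,\bullet)\otimes\MQ\to\mathcal N(j)$ \cite[Sect.~4]{Le94}. The exterior product makes $\mathcal N=\MQ\oplus\bigoplus_{j\geq1}\mathcal N(j)$ a commutative differential graded algebra. The degree zero homology of its bar complex is a connected graded commutative Hopf algebra, and $\mathcal M_F$ is the space of indecomposables of this Hopf algebra.

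The element $Li_p(a)$ is the class of an explicit cycle $\lambda_p(a)$ of weight $p$ in the bar complex. It is made up of the point $a$ and the polylogarithmic cycles $\rho_j(a)$ for $j\le p$, where $\rho_2(a)$ is Totaro's cycle. We only use that $\lambda_p(a)$ is a constructible family over $U$.

\begin{proof}[Proof of Theorem \ref{thm:polylog}]
Alternation and products preserve constructible families. So the weight $p$ part of the bar complex is the value at $F$ of a complex of sheaves $E$. It has a finite filtration whose graded pieces are finite sums of shifts of the complexes
$$\mathcal N(j_1)\otimes\ldots\otimes\mathcal N(j_r),\qquad j_i\geq1,\quad j_1+\ldots+j_r=p .$$
Hence $E$ is rationally of finite type, and Lemma \ref{lem:cells} gives a quasiisomorphism $\MQ[S_\bullet]\to E$.

Let $\epsilon$ be the Eulerian idempotent of the bar complex, that is, the convolution logarithm of the identity. It is a natural map of complexes. In positive weight, its kernel on a connected graded commutative Hopf algebra over $\MQ$ consists of the decomposable elements. So $\sum n_iLi_p(a_i)$ vanishes in $\mathcal M_F$ if and only if $\sum n_i\,\epsilon\lambda_p(a_i)$ vanishes in $H_0(E(F))$.

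The class of $\epsilon\lambda_p$ is a section of $H_0(E)$ over $U$. It is represented by a closed section $g$ of $\MQ[S_0]$ over $U$. Thus the relation holds if and only if $\sum n_ig(a_i)\in\partial\,\MQ[S_1(F)]$.

Put $G=U\sqcup S_0$. Choose a stratification of $U$ such that $g$ is a linear combination of morphisms on each stratum. For the $R_\nu$ take these strata, with the relations $[a]-g(a)$, and the components of $S_1$, with the relations $\partial[x]$. The quotient of $\MQ[G(F)]$ by these relations is $\MQ[S_0(F)]/\partial\,\MQ[S_1(F)]$, and $[a]$ maps to the class of $g(a)$. The theorem follows.
\end{proof}

\begin{rem}
The proof applies without change to any constructible family of degree zero cycles in the bar complex.
\end{rem}

\subsection{A remark on higher dimensions}

The restriction $\delta\le1$ entered only through Proposition \ref{prop:K}. With rational coefficients it can be replaced by a condition on the motive.

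\begin{cor}
Let $k$ be algebraically closed and let $X\subset\MP^m_k$ be smooth, projective and connected. Suppose that the rational Chow motive of $X$ is a direct summand of a finite sum of Tate twists of motives of smooth projective curves. Then, for all $p$ and $n$, assertions (i) and (ii) of Theorem \ref{thm:main} hold with rational coefficients for the varieties $X_F$, with $D$ and $d'$ independent of the field $F\supset k$.
\end{cor}

\begin{proof}
Take $B=\Spec(k)$ and $\cX=X$ in Section \ref{sec:setup}. The presheaf of rational motivic cohomology $S\mapsto R\Gamma(X\times S,\MQ(p))[2p]$ depends functorially on the motive of $X$. By the cancellation theorem, it is a retract of a finite sum of the analogous presheaves for curves, in various weights. So $\cZ$ is rationally of finite type. The proof of Theorem \ref{thm:main} now applies to the test system $\tau_{\le n}\cZ_{\le d}\otimes\MQ$.
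\end{proof}

By \cite{GG} the hypothesis holds, for instance, for all rationally connected complex threefolds.

\begin{rem}\label{rem:clemens}
The conclusion fails for a very general complex quintic threefold, already for $p=2$ and $n=0$. Curves of bounded degree fall into finitely many classes modulo algebraic equivalence. But by Clemens \cite{Cl}, the one-cycles modulo algebraic equivalence span a $\MQ$-vector space of infinite dimension.
\end{rem}

\end{document}
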